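\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\se}{\mathsf e}
\newcommand{\sm}{\mathsf m}
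\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Holomorphic discs and boundary rigidity for partially analytic simple metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Michel's boundary rigidity conjecture, in every dimension $n\ge3$, for pairs of smooth simple metrics which are locally real-analytic in $n-2$ of the $n$ variables. In dimension three, one analytic variable suffices. The charts may change from point to point and from one metric to the other. No curvature, convex foliation, genericity or closeness assumption is made. The proof embeds the space of geodesics, near a pencil, as a totally real submanifold of $\C^{2n-2}$, and characterizes pencils as the boundaries of holomorphic discs. A weighted $\dbar$-estimate carries this characterization from one metric to the other. The conjecture for arbitrary smooth metrics remains open.
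\end{abstract}

\tableofcontents

\section{Introduction}

This article concerns the nonlinear problem behind the geodesic X-ray transform, that of recovering a metric from the lengths of its geodesics.

Let $(M^n,g)$ be a compact connected manifold with a smooth metric. It is \emph{simple} if it is non-trapping, has strictly convex boundary and has no conjugate points. Write $\pi\colon SM\to M$ for the unit tangent bundle, $\varphi_t$ for the geodesic flow, $X$ for its generator, and $\partial_\pm SM$ for the inward and outward boundaries. Points and geodesics are related by the double fibration
\[
\partial_+SM\longleftarrow SM\stackrel{\pi}{\longrightarrow} M .
\]
Mazzeo and Monard \cite{MM} desingularized this diagram at the glancing set and obtained sharp mapping properties for the X-ray transform of functions. That transform is the linearization, within a conformal class, of the boundary distance function $d_g|_{\partial M\times\partial M}$. Boundary distances determine the left arrow together with the flow. Michel \cite{Mi} conjectured that they determine the right arrow as well: two simple metrics with the same boundary distances should differ by a diffeomorphism fixing $\partial M$.

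The main known results are the following.
\begin{itemize}
\item Pestov and Uhlmann \cite{PU} proved the conjecture for $n=2$. Local and global lens rigidity of surfaces is treated in the recent preprint \cite{Surf}.
\item In any dimension, it holds within a conformal class \cite{Mu}, for pairs of real-analytic metrics \cite{LSU}, for generic pairs \cite{SU}, and near the Euclidean and hyperbolic metrics \cite{BI1,BI2}. Yi \cite{Yi} proves it under a semidefiniteness condition on differences of distance functions.
\item For $n\ge3$, Stefanov, Uhlmann and Vasy \cite{SUV} recover the metric near a strictly convex boundary point, and globally in the presence of a strictly convex foliation. Simple manifolds need not have such a foliation \cite{Am,Lam}.
\item The linearized problem has recently been solved on all simple manifolds \cite{Pa}.
\end{itemize}

Our main result, Theorem \ref{thm:global}, interpolates between the theorem for surfaces and the theorem for analytic metrics. Any two of the variables may enter the metric in an arbitrary smooth way, provided the others enter analytically. Metrics of this kind can be glued with cutoff functions, so analytic continuation from the boundary is unavailable. We replace it by a local result, Theorem \ref{thm:local}, which continues an isometry across a hypersurface that is convex in a single direction. The absence of conjugate points always supplies such a direction.

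The idea is to recognize a point of $M$ through its \emph{pencils}, the circles of geodesics through that point which are tangent to a $2$-plane. Each pencil bounds a disc of complex directions. We construct $2n-2$ first integrals which extend holomorphically to these discs, and show that no other nearby loop of geodesics bounds a holomorphic disc. We then show that the pencils of the second metric do bound such discs.

On surfaces, fiberwise holomorphic first integrals are the central tool of \cite{PU}. They were interpreted as holomorphic functions on a transport twistor space by Bohr and Paternain \cite{BP}, and related to rigidity by Bohr, Monard and Paternain \cite{BMP}. The recovery of points from discs with boundary on a space of geodesics is due to LeBrun and Mason \cite{LM}, also for surfaces. Proposition \ref{prop:propagate} is in the spirit of the propagation theorems of Hanges--Treves \cite{HT} and Tumanov \cite{Tu}, and its proof uses H\"ormander's estimate fiber by fiber in the manner of Berndtsson \cite{Be}. A passage from local to global results by continuing a set of regular points also appears in \cite{Pa,Surf}.

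\section{Statement of the main results}

\subsection{Preliminaries: partial analyticity, pencils and discs}

Throughout, $n\ge3$ and all metrics are $C^\infty$.

\begin{Definition}\label{def:pa}
A metric is \emph{partially analytic} at $x_0$ if there is a smooth chart $(x_1,x_2,z)\in\R^2\times\R^{n-2}$ centered at $x_0$ in which its coefficients extend to smooth functions near $0\in\R^2\times\C^{n-2}$, holomorphic in $z$. Having chosen such a chart, we call $\{dx_1=dx_2=0\}\subset T_{x_0}M$ the \emph{analytic subspace}. A metric on $M$ is \emph{admissible} if the interior points where it is not partially analytic form a set of zero $(n-2)$-dimensional Hausdorff measure.
\end{Definition}

A \emph{first integral} will be a smooth function on an open subset of the projectivized bundle $\PP(TM)$ which is constant along geodesics. If $b$ is an oriented $2$-plane in $T_xM$ with positive basis $(e_1,e_2)$, set
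\[
D_b=\{[e_1+pe_2]:\ \Im p>0\}\subset\PP(T_xM\otimes\C).
\]
Its boundary is the pencil $\partial D_b=\PP(b)\subset \PP(T_xM)$. A function \emph{extends to $D_b$} if its restriction to $\partial D_b$ is the boundary value of a holomorphic function on $D_b$.

In any chart $(\zeta,z)\in\C\times\R^{n-2}$, we describe complex directions by
\begin{equation}\label{eq:dir}
v=\partial_{\bar\zeta}+\lambda\partial_\zeta+\beta\cdot\partial_z,\qquad (\lambda,\beta)\in\C\times\C^{n-2}.
\end{equation}
The real directions are those with $|\lambda|=1$ and $\beta=\lambda\bar\beta$. We write $b=(\zeta,z,q)$, $q\in\C^{n-2}$, for the plane $dz=\bar q\,d\zeta+q\,d\bar\zeta$ at the point $(\zeta,z)$, oriented by $\zeta$. Then
\begin{equation}\label{eq:disc}
D_b=\{\beta=q+\lambda\bar q,\ |\lambda|<1\},
\end{equation}
so $\lambda$ identifies $D_b$ with the unit disc $\D$. We always set $\rho=1-|\lambda|^2$ and $m=2n-2$.

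Finally, our local results concern a smooth function $\phi$ near $x_0$ and a unit vector $v_0\in T_{x_0}M$ such that
\begin{equation}\label{eq:convex}
\phi(x_0)=0,\quad d\phi(x_0)\ne0,\quad d\phi(v_0)=0,\quad \operatorname{Hess}\phi(v_0,v_0)<0 .
\end{equation}
Thus the geodesic tangent to $v_0$ touches $\{\phi\ge0\}$ from outside. Nothing is assumed about the other tangent directions.

\subsection{Main results}

Objects attached to a second metric $g'$ carry a prime.

\begin{Theorem}\label{thm:global}
Let $g$ and $g'$ be admissible simple metrics on $M$. If $d_g=d_{g'}$ on $\partial M\times\partial M$, then $g=\Psi^*g'$ for a diffeomorphism $\Psi$ of $M$ fixing $\partial M$ pointwise.
\end{Theorem}

\begin{Theorem}\label{thm:local}
Assume \eqref{eq:convex}. Let $g$ and $g'$ be metrics near $x_0$ which are partially analytic at $x_0$ and agree on $\{\phi\le0\}$. Let $\kappa$ be a smooth map from a neighborhood of $v_0$ in $SM$ to $S'M$ which sends $X$ to $X'$ and is the identity over $\{\phi\le0\}$. Then there is an isometry $\Psi$ from $g$ to $g'$ near $x_0$, equal to the identity on $\{\phi\le0\}$, such that $\kappa=d\Psi$ near $v_0$.
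\end{Theorem}

\begin{Remark}\label{rem:lens}
The existence of $\kappa$ expresses the equality of lens data for short geodesics near $v_0$. Indeed, suppose that $T>0$ is small and that $\varphi'_T\circ\varphi_{-T}=\varphi'_{-T}\circ\varphi_T$ near $v_0$. Call this map $\kappa$. For $v$ near $v_0$, the function $\phi(\pi\varphi_tv)$ is concave on $[-T,T]$. If $\phi(\pi v)\le0$, the geodesic therefore stays in $\{\phi\le0\}$ on $[0,T]$ or on $[-T,0]$. The two flows agree there, so $\kappa(v)=v$.
\end{Remark}

Theorem \ref{thm:local} rests on two results about a single metric. In both, $g$ is partially analytic at $x_0$, and $b_0\subset T_{x_0}M$ is an oriented plane transversal to the analytic subspace.

\begin{Theorem}\label{thm:discs}
There is a first integral $w$ with values in $\C^m$, defined near $\partial D_{b_0}$, with the following properties.
\begin{itemize}
\item[(i)] The map $w$ is a submersion onto a smooth totally real submanifold $E\subset\C^m$ of dimension $m$.
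\item[(ii)] For $b$ near $b_0$, $w$ extends to $D_b$. The extension $F_b(\lambda)$ is smooth in $b$ and $\lambda\in\overline\D$.
\item[(iii)] Let $F\colon\overline\D\to\C^m$ be continuous, holomorphic in $\D$, with $F(\partial\D)\subset E$. If $F$ is uniformly close enough to $F_{b_0}$, then $F=F_b\circ\sm$, where $\sm$ is an automorphism of $\D$ and $(b,\sm)$ is close to $(b_0,\id)$.
\end{itemize}
\end{Theorem}

\begin{Theorem}\label{thm:extend}
Assume \eqref{eq:convex}, and let $b_0$ have a positive basis $(v_0,e)$ with $d\phi(e)>0$. Let $u$ be a first integral near $\partial D_{b_0}$ which extends to $D_b$ for all $b$ near $b_0$ lying over $\{\phi\le0\}$. Then $u$ extends to $D_b$ for all $b$ near $b_0$.
\end{Theorem}

\subsection{Consequences and limitations}

\begin{Corollary}
Michel's conjecture holds for any two simple metrics, each of which is of one of the following kinds in some smooth coordinates.
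\begin{itemize}
\item[(a)] A metric on a ball which, away from the center, is smooth in the radius and locally uniformly analytic in the angular variables.
\item[(b)] A metric $G\big(x,\theta_1(f_1(x)),\dots,\theta_l(f_l(x))\big)$. Here $G$ and the $f_i$ are analytic, the hypersurfaces $\{f_i=0\}$ are regular and in general position, and the $\theta_i$ are arbitrary smooth functions on $\R$ that are analytic on $\R\setminus\{0\}$.
\end{itemize}
\end{Corollary}

\begin{proof}
In (a), only the center can be exceptional. In (b), near a point where at most two of the $f_i$ vanish, include those $f_i$ among the coordinates $x_1,x_2$. The remaining points form a set of dimension at most $n-3$.
\end{proof}

Case (a) covers anisotropic layered media whose layers need not be convex. Case (b) covers metrics patched together from analytic pieces by cutoff functions.

We do not prove the conjecture for general smooth metrics, and we need the hypothesis on both metrics. It is used for $g$ in order to produce holomorphic first integrals, and for $g'$ in Lemma \ref{lem:wedge}. The main estimate, Proposition \ref{prop:propagate}, is valid for every smooth metric.

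\paragraph{Structure of the article.}
Theorem \ref{thm:discs} is proved in Section \ref{sec:discs} and Theorem \ref{thm:extend} in Section \ref{sec:extend}. Section \ref{sec:proofs} derives Theorems \ref{thm:local} and \ref{thm:global} from them. Appendix \ref{sec:NN} contains a Newlander--Nirenberg theorem up to the edge of a wedge, which is needed in Section \ref{sec:discs}.

\section{Holomorphic first integrals}\label{sec:discs}

\subsection{Preliminaries: the flat model}

Allow $z$ to be complex in \eqref{eq:dir}, so that $(\zeta,z,\lambda,\beta)\in\C^m$. The real directions at real points form
\[
P=\{|\lambda|=1,\ \beta=\lambda\bar\beta,\ z=\bar z\}.
\]
The components of the map
\[
w^0=(\lambda,\beta,\xi,\eta),\qquad \xi=\zeta-\lambda\bar\zeta,\quad \eta=z-\beta\bar\zeta,
\]
are first integrals of the Euclidean metric. The hypersurface $\Sigma=P\cap\{\zeta+\lambda\bar\zeta=0\}$ meets each straight line in $P$ once and transversally. The map $w^0$ embeds it onto $E_0=w^0(P)$. At $(\lambda,0,0,0)$, $|\lambda|=1$, the tangent space of $E_0$ is the totally real space
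\begin{equation}\label{eq:tangent}
T_\lambda=\{\Re(\bar\lambda\dot\lambda)=0,\ \ \dot\beta=\lambda\overline{\dot\beta},\ \ \dot\xi=-\lambda\overline{\dot\xi},\ \ \dot\eta=\overline{\dot\eta}\}.
\end{equation}

Near $P$ we use blown-up coordinates $(\lambda,b,s)$, with $\lambda\in\overline\D$, $b=(\zeta,z,q)$ a real plane and $s\in\R^{n-2}$. They represent the point $(\zeta,\,z+i\rho s,\,\lambda,\,q+\lambda\bar q)$. Thus $D_b$ is obtained by fixing $b$ and setting $s=0$. On the target, define
\[
\se=(\xi+\lambda\bar\xi,\ \beta-\lambda\bar\beta,\ \eta-\bar\eta-\bar\beta\xi).
\]
Both $\rho$ and $\se$ vanish on $E_0$, and a direct computation gives
\begin{equation}\label{eq:inverse}
\se\circ w^0=\rho\,(\zeta,\ q,\ 2is-q\bar\zeta),\qquad z=\Re(\eta+\beta\bar\zeta).
\end{equation}
For $\rho>0$ these formulas invert $w^0$: the blown-up coordinates are smooth functions of the target point and of $\se/\rho$.

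For small $\delta>0$ and vectors $\omega$ with $|\omega|\le\delta$, put
\begin{gather*}
r_\omega=-\rho+|\se|^2+\Re\langle\omega,\se\rangle,\qquad r_*=|\beta|^2+|\xi|^2+|\eta|^2-\delta^2(1+\rho),\\
r=\max\big(r_*,\ \max_\omega r_\omega\big),\qquad \Omega=\{r<0\}.
\end{gather*}
Along $\overline\D\times\{0\}$, the Levi form of $r_0$ is $|d\lambda|^2+(1+|\lambda|^2)(|d\beta|^2+|d\xi|^2)+2|d\eta|^2$. So, for $\delta$ small, $r_*$ and all $r_\omega$ are strictly plurisubharmonic near $\overline\Omega$.

The radial derivative of $r_*$ on $\{r_*=0\}$ is $4\delta^2$. That of $r_\omega$ on $\{r_\omega=0\}\cap\overline\Omega$ is $2+O(\delta^2)$. Hence $\Omega$ is a bounded star-shaped Lipschitz domain. For small $h$, the set $\Omega_h=\{r<h\}$ lies between the $h/C$- and $Ch$-neighborhoods of $\Omega$. Fix such a $\delta$.

On $\Omega$ we have $|\se|<\rho/\delta$, so $(w^0)^{-1}(\Omega)$ is bounded in the blown-up coordinates. It contains $\{\rho>0,\ |b|+|s|\le c\}$ for some $c>0$.

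The following lemma is proved in Appendix \ref{sec:NN}.

\begin{Lemma}\label{lem:NN}
There is an integer $k$ with the following property. Let the vector fields $Z_j=\partial_{\bar j}+\sum_l(\mu_0)_j^l\partial_l$, with $\mu_0\in C^\infty(\overline\Omega)$, span an integrable complex structure on $\Omega$. If $\|\mu_0\|_{C^k}$ is small enough, there is a smooth diffeomorphism $\Xi$ of $\C^m$ with $Z_j\Xi=0$ on $\Omega$. Moreover $\|\Xi-\id\|_{C^3}\to0$ as $\|\mu_0\|_{C^k}\to0$.
\end{Lemma}

\subsection{Construction of $w$: proof of Theorem \ref{thm:discs} (i) and (ii)}

Take a chart as in Definition \ref{def:pa}, with $\zeta=x_1+ix_2$. After subtracting a linear function of $(x_1,x_2)$ from $z$, and reflecting $x_2$ if necessary, we have $b_0=(0,0,0)$. Dilate the coordinates by a small factor $\eps$. The Christoffel symbols $\Gamma$ are then holomorphic in $z$ and tend to $0$ in $C^\infty$ on bounded sets as $\eps\to0$.

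With $v$ as in \eqref{eq:dir}, the geodesic equation is encoded by
\[
\mathsf X=v+\big(\lambda\Gamma^{\bar\zeta}-\Gamma^\zeta\big)(v,v)\,\partial_\lambda+\big(\beta\Gamma^{\bar\zeta}-\Gamma^z\big)(v,v)\cdot\partial_\beta .
\]
Its coefficients are holomorphic in $(z,\lambda,\beta)$. The fields $\mathsf X,\partial_{\bar z},\partial_{\bar\lambda},\partial_{\bar\beta}$ therefore commute, and they span a complex structure $\cV$ on $\{|\lambda|<1\}$. By \eqref{eq:disc}, each $D_b$ is a complex curve.

Fix a closed box $\cW$ in the variables $(b,s)$, with $\lambda$ ranging over $\overline\D$, whose relative interior contains the closure of $(w^0)^{-1}(\Omega)$. On a large compact part of $P$, let $w^\eps$ be the map which follows the geodesic until it meets $\Sigma$ and then applies $w^0$. It is a first integral and a submersion into $E_0$, and $w^\eps\to w^0$ in $C^\infty$.

For fixed $\zeta$, the set $P$ is maximally totally real in the variables $(z,\lambda,\beta)$. So $w^\eps-w^0$ has an almost analytic extension $f$ in these variables: $\dbar f$ vanishes to infinite order on $P$. By Borel's construction we can arrange that $f\to0$ in any one prescribed $C^l$ norm.

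Put $\widetilde w=w^0+f$. Then $\mathsf X\widetilde w$ is almost analytic and vanishes on $P$, so it too is flat on $P$. Consequently, for the above frame of $\cV$,
\begin{equation}\label{eq:flat}
\cV\widetilde w\ \text{ is flat on } P,\qquad \cV\widetilde w\to0\ \text{ in } C^{l-1}.
\end{equation}

Since $\widetilde w$ maps $P$ into $E_0$, the functions $\rho\circ\widetilde w$ and $\se\circ\widetilde w$ on $\cW$ are divisible by $\rho$. The quotients converge to their flat values. By \eqref{eq:inverse}, $\widetilde w=w^0\circ\Theta$, where $\Theta$ is smooth on $\cW$ up to $\rho=0$, preserves $\{\rho=0\}$, and tends to the identity in $C^{l-1}$. Thus, for small $\eps$, $\widetilde w$ is a diffeomorphism from the interior of $\cW$ onto a set containing $\Omega$. Each derivative of its inverse is bounded by a power of $\rho^{-1}$.

The inverse of the matrix of the frame $(\cV,\overline\cV)$ applied to $(\widetilde w,\overline{\widetilde w})$ is then bounded by a fixed power of $\rho^{-1}$. By \eqref{eq:flat}, the same holds for the inverse of the block $\cV\overline{\widetilde w}$. The structure $\widetilde w_*\cV$ on $\Omega$ is therefore spanned by fields $Z_j$ as in Lemma \ref{lem:NN}, with
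\[
\mu_0\circ\widetilde w=(\cV\overline{\widetilde w})^{-1}\,\cV\widetilde w .
\]
Flatness absorbs all the negative powers of $\rho$. Hence $\mu_0\in C^\infty(\overline\Omega)$, and $\mu_0\to0$ in $C^k$ if $l$ was chosen large enough.

Let $\Xi$ be given by Lemma \ref{lem:NN} and set $w=\Xi\circ\widetilde w$. On $P$, near $\partial D_{b_0}$, this is a first integral and a submersion onto an open subset $E$ of $\Xi(E_0)$, which is totally real. It is $\cV$-holomorphic on $\widetilde w^{-1}(\Omega)$, which contains $D_b$ for $|b|\le c/2$. This proves (i) and (ii). Note that $F_b(\lambda)$ converges in $C^2$, jointly in $(b,\lambda)$, to
\[
F^0_b(\lambda)=\big(\lambda,\ q+\lambda\bar q,\ \zeta-\lambda\bar\zeta,\ z-(q+\lambda\bar q)\bar\zeta\big).
\]

\subsection{Rigidity of the discs: proof of Theorem \ref{thm:discs} (iii)}

View the Hardy space $H^2(\D)^m$ as a real Hilbert space. Let $\mathcal K$ be the subspace of maps $D$ with $D(\lambda)\in T_\lambda$ on the circle, and let $\pr$ be the orthogonal projection onto $\mathcal K$.

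The four conditions in \eqref{eq:tangent} relate the $i$-th Fourier coefficient of a component to the conjugate of its $(j-i)$-th coefficient, with $j=2,1,1,0$ respectively. It follows that $\dim\mathcal K=3n-1$ and that
\begin{equation}\label{eq:RH}
\|D-\pr D\|_{L^2}\le C\,\big\|\operatorname{dist}(D(\lambda),T_\lambda)\big\|_{L^2}.
\end{equation}
It also follows that the differential of $(b,\sm)\mapsto F^0_b\circ\sm$ at $(b_0,\id)$ is an isomorphism onto $\mathcal K$. So, for small $\eps$, the map $(b,\sm)\mapsto\pr(F_b\circ\sm)$ is a local diffeomorphism at $(b_0,\id)$.

Given $F$ as in (iii), we can thus choose $(b,\sm)$ near $(b_0,\id)$ so that $D=F-F_b\circ\sm$ satisfies $\pr D=0$. For $|\lambda|=1$, the vector $D(\lambda)$ is a secant of $E$ with both ends near $F_{b_0}(\lambda)$. If $\eps$ and $\sup|F-F_{b_0}|$ are small, then $\operatorname{dist}(D(\lambda),T_\lambda)\le|D(\lambda)|/(2C)$. Now \eqref{eq:RH} gives $D=0$. \qed

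\section{Continuation of holomorphic extendibility}\label{sec:extend}

We prove Theorem \ref{thm:extend} in two steps. The first extends $u$ to the part of $D_b$ near the convex direction.

\begin{Lemma}\label{lem:wedge}
Under the hypotheses of Theorem \ref{thm:extend}, the following holds.
\begin{itemize}
\item[$(*)$] There is a neighborhood $\Delta$ of $[v_0]$ in $\PP(TM\otimes\C)$ such that, for all $b$ near $b_0$, $u$ extends continuously to $\overline{D_b}\cap\Delta$ and holomorphically to $D_b\cap\Delta$, with a bound independent of $b$.
\end{itemize}
\end{Lemma}

The second step needs no analyticity.

\begin{Proposition}\label{prop:propagate}
Let $g$ be any smooth metric, assume \eqref{eq:convex}, and let $b_0$ have a positive basis $(v_0,e)$ with $d\phi(e)>0$. Let $u$ be a first integral near $\partial D_{b_0}$ which satisfies $(*)$ and extends to $D_b$ for all $b$ near $b_0$ over $\{\phi\le0\}$. Then $u$ extends to $D_b$ for all $b$ near $b_0$.
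\end{Proposition}

\subsection{Near the convex direction: proof of Lemma \ref{lem:wedge}}

We use the edge-of-the-wedge theorem of Ajrapetyan and Henkin \cite{AH} in the following form; see also \cite{Tu}.

\emph{Let $E\subset\C^m$ be a smooth totally real submanifold of dimension $m$, and let $p_0\in E$. Let $M_1,\dots,M_m$ be smooth manifolds of dimension $m+1$ with boundary $E$ near $p_0$, whose inward directions at $p_0$ form a basis of $\C^m/T_{p_0}E$. Then every continuous function on $\bigcup M_j$ which is CR on each $M_j$ extends holomorphically to a wedge with edge $E$ near $p_0$, continuously up to the edge. The cone of the wedge can be any open cone compactly contained in the open positive span of these directions.}

Take $w$, $E$ and $F_b$ from Theorem \ref{thm:discs}, and let $p_0=w([v_0])$. Let $\gamma$ be the geodesic with $\dot\gamma(0)=v_0$. Near a short segment of $[\dot\gamma]$ we can write $u=\widetilde u\circ w$, with $\widetilde u$ smooth on $E$ near $p_0$.

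The differential of $w$ identifies $T_{p_0}E$ with the space of normal Jacobi fields along $\gamma$. For $a\perp\dot\gamma(t)$, the tangent vector to the curve $p\mapsto[\dot\gamma(t)+pa]$ at $p=0$ corresponds to the field with $J(t)=0$ and $\dot J(t)=a$. Let $\ell(t)$ be the space of normal Jacobi fields vanishing at $t$.

We may assume $e\perp v_0$. Let $J_0\in\ell(0)$ satisfy $\dot J_0(0)=e$. For small $T>0$ we have $T_{p_0}E=\ell(T)\oplus\ell(-T)$. Accordingly $J_0=J_++J_-$, and $\dot J_\pm(\pm T)\to e/2$ as $T\to0$. Fix $T$ small. Choose bases $a_1^\pm,\dots,a^\pm_{n-1}$ of $\dot\gamma(\pm T)^\perp$, close to $\dot J_\pm(\pm T)$ and having this vector in the interior of their positive span. The planes $(\dot\gamma(\pm T),a_j^\pm)$ are close to $b_0$, and they lie over $\{\phi<0\}$ by \eqref{eq:convex}.

Fix one of these vectors, $a=a_j^\pm$, and a hypersurface $H$ through $\gamma(\pm T)$ transversal to $\gamma$. Choose a $1$-form $\theta$ equal to $\dot\gamma^\flat$ at $\gamma(\pm T)$, and extend $a$ to a vector field in $\ker\theta$. The vectors $v$ over $H$ which are near $\dot\gamma(\pm T)$ and satisfy $\theta(v)=1$ parametrize $E$ near $p_0$. Define
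\[
M_j^\pm=\{w([v+isa]):\ 0\le s<s_0\},
\]
where $w$ denotes its extension to the disc of the plane $(v,a)$.

This is a smooth manifold with boundary $E$, foliated by the complex curves $p\mapsto w([v+pa])$. Its inward direction at $p_0$ is $iJ_j^\pm$, where $J_j^\pm\in\ell(\pm T)$ has derivative $a_j^\pm$ at $\pm T$. By hypothesis $u$ extends to each of the discs involved, so $\widetilde u$ extends to a continuous CR function on $M_j^\pm$. The $m$ fields $J_j^\pm$ form a basis of $T_{p_0}E$, and $J_0$ is in the interior of their positive span. Hence $\widetilde u$ extends holomorphically to a wedge whose cone contains $iJ_0$.

For $b$ near $b_0$, choose a basis $(v_b,e_b)$ near $(v_0,e)$. For small $p$ with $\Im p>0$,
\[
w([v_b+pe_b])=w([v_b+(\Re p)e_b])+i\,\Im p\,(J_0+o(1)),
\]
where $o(1)$ is small with $p$ and $b-b_0$. This point lies in the wedge. Composing the extension of $\widetilde u$ with $F_b$ gives $(*)$. \qed

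\subsection{Along the disc: proof of Proposition \ref{prop:propagate}}

\paragraph{Step 1: scaling.}
Compose normal coordinates at $x_0$ with a linear map, so as to obtain coordinates $(t,y,z)$ in which
\[
\partial_t\in\R_+v_0,\qquad \partial_y\in\R_+e,\qquad d\phi(0)=dy,\qquad \partial_t^2\phi(0)=-2 .
\]
Pull back by the dilation $(t,y,z)\mapsto(\eps t,\eps^2y,\eps^{5/2}z)$. The Christoffel symbols vanish at the origin, so the rescaled ones are $O(\eps^{1/2})$ in $C^\infty$ on bounded sets. Also $\eps^{-2}\phi\to y-t^2$.

Use \eqref{eq:dir} and \eqref{eq:disc} in the new coordinates, with $\zeta=t+iy$, and let
\[
B=\{b:\ |b|<\tfrac12\},\qquad |b|^2=|\zeta|^2+|z|^2+|q|^2 .
\]
As $\eps\to0$, all planes in $\overline B$ tend to $b_0$. Moreover, all points of their discs outside a fixed neighborhood of $\lambda=-1$ tend to $[v_0]$.

Regard $u$ as a function on $\overline B\times\partial\D$, and consider the functionals
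\[
\ell_b(H)=\int_{\partial\D}u(b,\lambda)H(\lambda)\,d\lambda,\qquad H\ \text{holomorphic}.
\]
The function $u$ extends to $D_b$ exactly when $\ell_b=0$. This is the case over $\{\phi\le0\}$.

Let $\cO$ be a neighborhood of $-1$ in $\overline\D$. For $\eps$ small and any $N$, we claim that
\begin{equation}\label{eq:local}
|\ell_b(H)|^2\le C_N\int_{\cO}|H|^2\rho^N\,dA,\qquad b\in\overline B .
\end{equation}
To see this, take an almost analytic extension of $u(b,\cdot)$. Where the holomorphic extension given by $(*)$ exists, the difference of the two vanishes on the circle and has flat $\dbar$. Extending the difference by zero and using elliptic regularity, we find that it is $O(\rho^\infty)$, locally uniformly, with constants independent of $b$. Patching the two extensions gives one whose $\dbar$ is $O(\rho^\infty)$ and supported in $\cO$. Stokes' formula then gives \eqref{eq:local}.

\paragraph{Step 2: vector fields.}
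Parallel transport maps each $\overline{D_b}$ biholomorphically onto another such disc. This defines horizontal lifts to $\overline B\times\overline\D$. Let $A_0$ be the lift of $\partial_\zeta+\bar q\cdot\partial_z$, let $A_j=i\partial_{q_j}$ for $1\le j\le n-2$, and set
\begin{equation}\label{eq:L}
L_j=\bar A_j+\lambda A_j,\qquad\text{so that}\qquad \rho\bar A_j=L_j-\lambda\bar L_j .
\end{equation}
These fields are tangent to $\{\rho=0\}$. In $A_j$ and $\bar A_j$, the coefficients of the $b$-derivatives are independent of $\lambda$, and the coefficient of $\partial_\lambda$ is a polynomial in $\lambda$. In particular their commutators with $\partial_{\bar\lambda}$ are multiples of $\partial_{\bar\lambda}$. As $\eps\to0$, $A_0\to\partial_\zeta+\bar q\cdot\partial_z$ in $C^\infty$. We refer to this limit as the flat case.

On $\{\rho=0\}$, the field $L_0$ projects to a multiple of the geodesic field. The other $L_j$ annihilate $\beta=q+\lambda\bar q$. Thus $L_ju=0$ for all $j$.

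Clearly $[L_j,\bar L_j]=0$ for $j\ge1$. For $j=0$ we claim that
\begin{equation}\label{eq:comm}
[L_0,\bar L_0]=Y-\bar Y,\qquad Y=\sum_{j\ge0}\alpha_jL_j+\alpha\rho\,\partial_{\bar\lambda},
\end{equation}
with smooth coefficients tending to $0$ as $\eps\to0$. Indeed,
\[
[L_0,\bar L_0]=\rho[\bar A_0,A_0]+(L_0\bar\lambda)L_0-(\lambda L_0\bar\lambda+\bar L_0\lambda)A_0 .
\]
On $\{\rho=0\}$ we have $\bar L_0=\bar\lambda L_0$ and $L_0|\lambda|^2=0$. So the last coefficient is divisible by $\rho$.

Next, $[\bar A_0,A_0]$ has no $\zeta$- or $z$-component. To check this, write the plane as the span of $E_1=\partial_t+q'\cdot\partial_z$ and $E_2=\partial_y+q''\cdot\partial_z$, with horizontal lifts $X_1$ and $X_2$. Since the plane is transported in parallel, it contains $(X_1q'')\cdot\partial_z+\Gamma(E_1,E_2)$ and $(X_2q')\cdot\partial_z+\Gamma(E_2,E_1)$. By the symmetry of $\Gamma$ it contains $(X_1q''-X_2q')\cdot\partial_z$, which must therefore vanish. This vector is the projection of $[X_1,X_2]$ to $M$.

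The second identity in \eqref{eq:L} now shows that $[L_0,\bar L_0]$ is a smooth combination of the $L_j$, $\rho\partial_{\bar\lambda}$ and their conjugates. As it is purely imaginary, \eqref{eq:comm} follows.

For a real function $\Phi$, define
\[
a_j(\Phi)=\Re\big(L_j\bar L_j\Phi+\delta_{j0}\bar Y\Phi\big),\qquad c_j(\Phi)=\rho\,\partial_{\bar\lambda}\big(\rho^{-1}\bar L_j\Phi\big).
\]
If $\Phi$ is smooth up to $\{\rho=0\}$ and all $L_j\Phi$ vanish there, then $a_j(\Phi)/\rho$ and $c_j(\Phi)/\rho$ are smooth up to $\{\rho=0\}$.

\paragraph{Step 3: the weight.}
We use $\Phi=N\Phi_0+\tau\Phi_1$ with $N\ge1$ and $\tau\ge0$. The first term is
\[
\Phi_0=-\log\rho+|\zeta|^2/20 .
\]
It satisfies $(\Phi_0)_{\lambda\bar\lambda}=\rho^{-2}$, and $L_j\Phi_0=0$ for $j\ge1$. In the flat case, $a_0(\Phi_0)=(1+|\lambda|^2)/20$ and $\rho c_0(\Phi_0)=(\zeta+\lambda\bar\zeta)/20$. Since $L_0\log\rho$ is smooth and tends to $0$, the quantities $a_0(\Phi_0)$ and $\rho c_0(\Phi_0)$ converge uniformly to these values.

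To define $\Phi_1$, let
\[
k(b)=\tfrac1{200}-y+\tfrac23|\zeta|^2-\tfrac16|b|^2 .
\]
In the flat case, $L_0\bar L_0k=\frac12(1+|\lambda|^2)-\frac13|q+\lambda\bar q|^2\ge\frac13$ on $\overline B\times\overline\D$. On $\overline B\cap\{y\ge t^2\}$ we have $|\zeta|^2\le\frac32y$, so $k\le\frac1{200}-\frac16|b|^2$. Hence, for small $\eps$,
\begin{equation}\label{eq:k}
k\le-\tfrac1{200}\quad\text{on}\quad B_1:=\overline B\cap\{|b|\ge\tfrac14,\ \phi\ge0\},
\end{equation}
while $k\ge\frac1{400}$ on a ball $B_0\subset\{|b|<\frac14\}$ about $b_0$.

Let $\omega_0\ge0$ be a smooth function on the circle with mean $1$, supported near $\lambda=1$. For real directions with $\lambda$ near $1$, let $\Lambda$ be the value of $\lambda$ at the point where the geodesic crosses $\{t=0\}$. Let $\omega(b,\cdot)$ be the harmonic extension of $\omega_0(\Lambda(b,\cdot))$, the latter being extended by zero to the whole circle. For a small constant $\sigma>0$, set
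\[
\Phi_1=4\omega+\rho\,(\sigma k-1).
\]
On $\{\rho=0\}$ this is a first integral, so all $L_j\Phi_1$ vanish there. It satisfies $(\Phi_1)_{\lambda\bar\lambda}=1-\sigma k$. As $\eps\to0$, $\omega$ converges in $C^\infty$ to the Poisson integral of $\omega_0$, which is independent of $b$. So $a_0(\Phi_1)/\rho\to\sigma L_0\bar L_0k$ and $c_0(\Phi_1)/\rho\to\sigma\bar A_0k$ uniformly.

We now make the choices in order. First take $\sigma$ so small that, in the flat case, $1-\sigma k\ge\frac12$ and $|c_0(\Phi_1)|^2\le\frac15a_0(\Phi_1)(\Phi_1)_{\lambda\bar\lambda}$. The Poisson kernel $\rho/|\lambda-\lambda'|^2$ is at least $\rho/4$, and its quotient by $\rho$ tends to $\frac14$ as $(\lambda,\lambda')\to(-1,1)$. So we can next choose $\cO$ and $\omega_0$ such that, in the flat case, $4\omega\ge\rho$ on $\D$ and $4\omega\le(1+\sigma/400)\rho$ on $\cO$. Finally, fix $\eps$ so small that \eqref{eq:local} and \eqref{eq:k} hold, that
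\begin{equation}\label{eq:signs}
\Phi_1\ge\frac{\sigma\rho}{800}\ \text{ on } B_0\times\D,\qquad \Phi_1\le0\ \text{ on } B_1\times\cO,
\end{equation}
and that $|c_0(\Phi_i)|^2\le\frac14a_0(\Phi_i)(\Phi_i)_{\lambda\bar\lambda}$ for $i=0,1$, with $a_0(\Phi_0)$ and $a_0(\Phi_1)/\rho$ bounded below by positive constants.

Write $a_j=a_j(\Phi)$, $c_j=c_j(\Phi)$ and $\mu=N+\tau\rho$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:levi}
\begin{gathered}
\Phi_{\lambda\bar\lambda}\ge N\rho^{-2}+\tau/2,\qquad a_0\ge\mu/C,\qquad |c_0|^2\le\tfrac14a_0\Phi_{\lambda\bar\lambda},\\
|a_j|\le C\mu,\qquad |c_j|^2\le C\mu\,\Phi_{\lambda\bar\lambda}\qquad(j\ge0).
\end{gathered}
\end{equation}
Here and in Step 4, $C$ is independent of $N$ and $\tau$.

\paragraph{Step 4: the estimate.}
Let $h(b,\cdot)$ be the element of the Bergman space $A^2(\D,e^{-\Phi(b,\cdot)})$ representing $\ell_b$:
\[
\ell_b(H)=\int_\D H\,\bar h\,e^{-\Phi}\,dA .
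\]
The function $h$ is smooth on $\overline B\times\overline\D$. Indeed, $e^{-\Phi}$ is $\rho^N$ times a smooth positive function. So $h$ is obtained by applying the inverse of a positive Toeplitz operator on the fixed space $A^2(\D,\rho^N)$ to the representative of $\ell_b$ in that space. Both depend smoothly on $b$, and also on the angle when the disc is rotated. All derivatives of $h$ in $b$ and $\arg\lambda$ therefore lie in $A^2(\D,\rho^N)$, which gives smoothness.

Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(B\times\D,e^{-\Phi})$, and put $L_j^\#=-\bar L_j+\bar L_j\Phi$. This is the adjoint of $L_j$, up to a smooth function independent of $\Phi$.

Let $H(b,\lambda)$ be a polynomial in $\lambda$ with coefficients in $C_c^\infty(B)$. Integrate $L_ju=0$ by parts against $H\,d\lambda\,db$ on $B\times\partial\D$. This gives $\int_B\ell_b(L_jH+d_jH)\,db=0$, where the divergence $d_j$ is a polynomial in $\lambda$. In other words, $\langle L_jH+d_jH,h\rangle=0$. Hence there are smooth functions $r_j$, independent of $\Phi$, such that
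\[
U_j=L_j^\#h+r_jh
\]
is orthogonal to the Bergman space on every disc. H\"ormander's estimate \cite{Ho} in one variable gives, for each $b$,
\begin{equation}\label{eq:Hor}
\int_\D|U_j|^2e^{-\Phi}dA\le\int_\D\frac{|\partial_{\bar\lambda}U_j|^2}{\Phi_{\lambda\bar\lambda}}\,e^{-\Phi}dA .
\end{equation}
Since $h$ is holomorphic, $\partial_{\bar\lambda}\bar L_jh=\bar A_jh$. By \eqref{eq:L},
\begin{equation}\label{eq:dU}
\partial_{\bar\lambda}U_j=c_jh-\rho^{-1}\big(L_jh+\lambda L_j^\#h\big)+(\partial_{\bar\lambda}r_j)h .
\end{equation}

Choose $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$ and $\chi=1$ for $|b|\le\frac14$. Set $f=\chi h$ and
\[
S=\|\mu^{1/2}f\|,\qquad R=\sum_j\big(\|L_jf\|+\|L_j^\#f\|\big),\qquad \cE=\|1_{\{|b|\ge1/4\}}h\| .
\]
Note that $\|f\|\le N^{-1/2}S$. Multiply \eqref{eq:Hor} by $\chi^2$, integrate in $b$, and use \eqref{eq:dU} together with $\Phi_{\lambda\bar\lambda}\ge N\rho^{-2}$. We obtain
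\begin{equation}\label{eq:first}
\|L_j^\#f\|\le\big\|\Phi_{\lambda\bar\lambda}^{-1/2}c_jf\big\|+CN^{-1/2}(R+S)+C\cE .
\end{equation}

On the other hand, $[L_j,L_j^\#]=L_j\bar L_j\Phi+\delta_{j0}(\bar Y-Y)$ by \eqref{eq:comm}, and
\[
\langle\bar Yf,f\rangle=\langle(\bar Y\Phi)f,f\rangle-\langle f,Yf\rangle+O(\|f\|^2).
\]
There are no boundary terms, since all the fields are tangent to $\{\rho=0\}$. As $f$ is holomorphic in $\lambda$, we have $Yf=\sum\alpha_jL_jf$. Therefore
\begin{equation}\label{eq:second}
\Big|\,\|L_j^\#f\|^2-\|L_jf\|^2-\langle a_jf,f\rangle\Big|\le CN^{-1/2}S(R+S).
\end{equation}

By the second line of \eqref{eq:levi}, the estimates \eqref{eq:first} and \eqref{eq:second} give $R\le C(S+\cE)$ for large $N$. Now apply them with $j=0$ and use the first line of \eqref{eq:levi}:
\begin{align*}
\langle a_0f,f\rangle&\le\|L_0^\#f\|^2+CN^{-1/2}(S+\cE)^2\\
&\le\tfrac12\langle a_0f,f\rangle+CN^{-1/2}S^2+C\cE^2 .
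\end{align*}
Since $a_0\ge\mu/C$, we can fix $N$ so large that $S\le C\cE$ for all $\tau\ge0$.

\paragraph{Step 5: conclusion.}
The norm of $h(b,\cdot)$ is the norm of $\ell_b$ on $A^2(\D,e^{-\Phi})$. It vanishes over $\{\phi\le0\}$. On $B_1$ it is bounded independently of $\tau$, by \eqref{eq:local} and \eqref{eq:signs}. So $\cE$, and hence $\|f\|$, stays bounded as $\tau\to\infty$. For every $i\ge0$, the first inequality in \eqref{eq:signs} gives
\[
\int_{B_0}|\ell_b(\lambda^i)|^2\,db\le C\|f\|^2\int_\D e^{-\tau\sigma\rho/800}\,dA\longrightarrow0 .
\]
Thus $\ell_b=0$ on $B_0$. This proves Proposition \ref{prop:propagate}, and with it Theorem \ref{thm:extend}. \qed

\section{Proofs of the main results}\label{sec:proofs}

We shall repeatedly use the following observation. Suppose that $\kappa$ sends $X$ to $X'$, and that $\pi\circ\kappa=\Psi\circ\pi$ on an open subset of $SM$. Differentiating along $X$ gives $\kappa=d\Psi$ there. Then $\Psi$ is a local isometry, because a quadratic form is determined by its values on an open set of unit vectors.

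\subsection{The local result: proof of Theorem \ref{thm:local}}

It suffices to prove the theorem with $v_0$ replaced by some nearby unit vector in $\ker d\phi(x_0)$. Indeed, once $\Psi$ has been found, $\kappa$ and $d\Psi$ both intertwine the flows and are the identity over $\{\phi<0\}$ near $x_0$. The orbit of the original $v_0$ enters this set immediately, so the two maps also agree near that vector.

The analytic subspaces of $g$ and $g'$ have dimension $n-2$, so we may assume that $v_0$ lies in neither. Choose $e$ with $d\phi(e)>0$ such that the oriented plane $b_0=(v_0,e)$ is transversal to both subspaces.

We first extend $\kappa$ to a neighborhood of the unit circle of $b_0$. Near $-v_0$, put $\kappa(v)=-\kappa(-v)$. Every other vector of the circle is transversal to $\{\phi=0\}$. Near such a vector, put $\kappa(v)=\varphi'_{-s(v)}\varphi_{s(v)}(v)$, where $s(v)$ is the small time at which the geodesic meets $\{\phi=0\}$. This is the only germ which sends $X$ to $X'$ and is the identity over $\{\phi\le0\}$. So the definitions are compatible.

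The resulting map is a diffeomorphism near the circle and commutes with $v\mapsto-v$. It also preserves the canonical contact forms. These are invariant under the flows, and every orbit reaches $\{\phi<0\}$, where $\kappa$ is the identity.

Let $w$, $E$ and $F_b$ be given by Theorem \ref{thm:discs} for $g$. Then $w\circ\kappa^{-1}$ is a first integral of $g'$ near $\partial D_{b_0}$, with values in $E$, and it equals $w$ over $\{\phi\le0\}$. Apply Theorem \ref{thm:extend} to its components, with the metric $g'$. We find that it extends to $D_{b'}$ for all $b'$ near $b_0$.

By the maximum principle, these extensions tend uniformly to $F_{b_0}$ as $b'\to b_0$. By Theorem \ref{thm:discs} (iii), each of them has the form $F_b\circ\sm$ with $(b,\sm)$ near $(b_0,\id)$.

The fibers of the submersion $w$ are locally the geodesics. So, as $v'$ runs over the $g'$-unit circle of $b'$,
\[
\kappa^{-1}(v')=\varphi_{t(v')}\big(v(v')\big),
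\]
where $v(v')$ lies on the $g$-unit circle of $b$, and $t$ is small and smooth. Both $v$ and $t$ are odd in $v'$. The contact forms vanish on curves in the fibers of $\pi$ and take the value $1$ on the geodesic fields. Pulling back the contact form of $g$ by both sides therefore gives $dt=0$. Being odd, $t$ vanishes.

Hence $\pi\circ\kappa^{-1}$ is constant on the unit circle of every plane near $b_0$. At each vector near $v_0$, the tangents to these circles span the tangent space of the fiber. So $\pi\circ\kappa^{-1}$ is constant along the fibers near $v_0$. By the observation above, $\kappa=d\Psi$ near $v_0$ for a local isometry $\Psi$. It is the identity on $\{\phi\le0\}$ because $\kappa$ is. \qed

\subsection{The global result: proof of Theorem \ref{thm:global}}

\paragraph{The conjugacy.}
We use \cite[Theorem 1.1]{SUV}: if $n\ge3$, if $\partial M$ is strictly convex at $p$ for two smooth metrics, and if their boundary distances agree near $(p,p)$, then the metrics are isometric near $p$ by a map fixing the boundary. These isometries are the identity in boundary normal coordinates. So they patch together to an isometry $\Psi_0$ between collars.

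Simple metrics with the same boundary distances have the same scattering relation and exit times \cite{Mi,PSU}. The formula
\[
\kappa(\varphi_tv)=\varphi'_t(d\Psi_0v),\qquad v\in\partial_+SM,
\]
therefore defines a diffeomorphism $\kappa\colon SM^o\to S'M^o$ over the interior $M^o$, and the same formula holds for $v\in\partial_-SM$. By convexity, a geodesic through a point near $\partial M$ reaches the boundary inside the collar in at least one direction. Thus $\kappa=d\Psi_0$ over a thinner collar.

Let $\cU\subset SM^o$ be the open set of vectors near which $\pi\circ\kappa$ is constant along the fibers. Its complement is compact. It suffices to show that $\cU$ is dense. In that case $\pi\circ\kappa$ has zero vertical derivative everywhere. So $\kappa=d\Psi$ for a bijective local isometry $\Psi$ of $M^o$, which agrees with $\Psi_0$ near the boundary.

\paragraph{An extremal geodesic.}
Let $\cG$ be the interior of $\partial_+SM$, viewed as the connected $(2n-2)$-dimensional manifold of oriented geodesics. Let $\cG_{\rm reg}$ be the set of geodesics whose orbits lie in $\cU$. It is open, and it contains the short geodesics.

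Consider the vectors $v\notin\cU$ such that $g$ is not partially analytic at $\pi v$, or $g'$ is not partially analytic at $\pi\kappa(v)$. By admissibility, they form a compact set of zero $(2n-3)$-dimensional measure. So does the image of this set in $\cG$. The complement $\cG^*$ of the image is therefore open, dense and connected. It contains $\cG_{\rm reg}$, and we shall show that $\cG_{\rm reg}=\cG^*$.

Suppose not. Then some coordinate ball contained in $\cG_{\rm reg}$ has a boundary point $\gamma\in\cG^*\setminus\cG_{\rm reg}$. So there is a smooth function $F$ near $\gamma$ with
\[
F(\gamma)=0,\qquad dF(\gamma)\ne0,\qquad \{F<0\}\subset\cG_{\rm reg}.
\]
View $F$ as a flow-invariant function near the orbit $\dot\gamma$. The symplectic form on $T_\gamma\cG$ identifies $dF(\gamma)$ with a nonzero normal Jacobi field $J$. The vertical gradient of $F$ at $\dot\gamma(t)$ has length $|J(t)|$. As there are no conjugate points, $J$ vanishes at most once.

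Suppose that $J(t_1)\neq0$. Near $\dot\gamma(t_1)$ we can use $F$ as one of the fiber coordinates. In a coordinate box, the set $\{F<0\}$ then has nonempty connected fibers. So $\kappa=d\Psi$ on this set, for a local isometry $\Psi$ defined on a full neighborhood of $\gamma(t_1)$.

For $t$ near $t_1$, it follows that $\dot\gamma(t)\in\cU$ if and only if $\kappa=d\Psi$ near $\dot\gamma(t)$. This condition does not depend on $t$, since both maps intertwine the flows. Thus $\{t:\dot\gamma(t)\in\cU\}$ is open and closed in $\{t:J(t)\ne0\}$, and it contains all times near the two ends of $\gamma$. Because $\gamma\notin\cG_{\rm reg}$, the field $J$ must have a zero, say at $t=0$, and
\begin{equation}\label{eq:exposed}
v_0:=\dot\gamma(0)\notin\cU,\qquad \dot\gamma(t)\in\cU\quad\text{for } t\ne0 .
\end{equation}

\paragraph{Application of the local result.}
Let $x_0=\gamma(0)$. Add to $F$ a large multiple of the squared coordinate distance to $\gamma$. This shrinks $\{F<0\}$ and does not change $dF(\gamma)$. It makes $v_0$ a nondegenerate minimum of $F$ on $S_{x_0}M$. For $x$ near $x_0$, let $\phi(x)$ be the minimum of $F$ on $S_xM$ near $v_0$, attained at $v(x)$.

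The function $\phi$ is smooth, $\phi(x_0)=0$, and $d\phi(x_0)\ne0$ because $dF\ne0$. Since $F(\dot\gamma(t))=0$ and the zero of $J$ is simple,
\[
\phi(\gamma(t))\le-c|J(t)|^2\le-c't^2 .
\]
So \eqref{eq:convex} holds.

Define $\Psi(x)=\pi\kappa(v(x))$ near $x_0$. Near $v_0$, the set $\{F<0\}$ projects onto $\{\phi<0\}$ with connected fibers. Hence $\kappa=d\Psi$ on this set, and $\Psi^*g'=g$ on $\{\phi\le0\}$. In particular $\Psi$ is a local diffeomorphism at $x_0$. Replace $g'$ by $\Psi^*g'$ and $\kappa$ by $d\Psi^{-1}\circ\kappa$. Since $\gamma\in\cG^*$, both metrics are partially analytic at $x_0$.

For small $T>0$, \eqref{eq:exposed} and the discussion preceding it show that $\kappa$ is the identity near $\dot\gamma(\pm T)$. So $\kappa=\varphi'_T\circ\varphi_{-T}=\varphi'_{-T}\circ\varphi_T$ near $v_0$. By Remark \ref{rem:lens}, Theorem \ref{thm:local} applies and gives $v_0\in\cU$. This contradicts \eqref{eq:exposed}. \qed

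\appendix

\section{Holomorphic coordinates up to the edge}\label{sec:NN}

We prove Lemma \ref{lem:NN} by a rapid iteration, of the kind used by Webster \cite{We} in the interior and by Gan and Gong \cite{GG} on strictly pseudoconvex domains. We write $\|\cdot\|_j$ for $C^j$ norms and use the standard tame estimates for products, compositions and inverses. Extend $\mu_0$ to $\C^m$ by Stein's extension operator for the Lipschitz domain $\Omega$.

\paragraph{One step.}
Let $\Xi-\id$ be smooth, compactly supported and small in $C^3$. Set
\[
a=\sup_\Omega|Z\Xi|,\qquad B_j=1+\|\Xi-\id\|_{j+1}+\|\mu_0\|_j .
\]
Let $h$ be small, with $a\le h^{m+3}$.

Define $\mu$ on $\Xi(\overline\Omega)$ by $Z\Xi=(Z\overline\Xi)(\mu\circ\Xi)$. Extend it to $\C^m$ by applying Stein's operator to $\mu\circ\Xi$. Then $\|\mu\|_0\le Ca$ and $\|\mu\|_j\le C_jB_j$.

On $\Xi(\overline\Omega)$, the transported structure is spanned by the fields $\partial_{\bar j}+\sum_l\mu_j^l\partial_l$. Regard $\mu$ as a vector-valued $(0,1)$-form. Integrability says that $\dbar\mu=Q(\mu,\nabla\mu)$ on $\Xi(\overline\Omega)$, with $Q$ bilinear. By Taylor's formula, for any $k\ge2$,
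\[
|\dbar\mu-Q(\mu,\nabla\mu)|\le C_kB_k\operatorname{dist}(\cdot,\Xi(\Omega))^{k-1}\qquad\text{on }\C^m .
\]

Let $\nu$ be the convolution of $\mu$ at scale $h$ with a Schwartz function whose Fourier transform equals $1$ near $0$. Then
\[
\|\nu\|_j\le C_jh^{-j}a,\qquad \|\mu-\nu\|_0\le C_kh^kB_k,\qquad \|\mu\|_1\le C_k(h^{-1}a+h^{k-1}B_k).
\]
Consequently, on $G=\Xi(\Omega_h)$,
\[
|\nabla^j\dbar\nu|\le C_{j,k}\,h^{-j-1}(a^2+h^kB_k).
\]

The functions $r_\omega\circ\Xi^{-1}$ and $r_*\circ\Xi^{-1}$ are plurisubharmonic near $\overline G$, so $G$ is pseudoconvex. By H\"ormander's theorem \cite{Ho}, we can write $\nu=\dbar f+\sigma$ on $G$, with $\sigma$ orthogonal to $\ker\dbar$ and
\[
\|f\|_{L^2}\le C\|\nu\|_{L^2},\qquad \|\sigma\|_{L^2}\le C\|\dbar\nu\|_{L^2}.
\]
The constant depends only on the diameter of $G$. With $\vartheta$ the formal adjoint of $\dbar$, we have $\dbar\sigma=\dbar\nu$, $\vartheta\sigma=0$ and $\vartheta\dbar f=\vartheta\nu$. Interior elliptic estimates on balls of radius $h/C$ give, on $\Xi(\Omega_{h/2})$,
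\[
|\nabla^jf|\le C_jh^{-m-j}a,\qquad |\sigma|\le C_kh^{-m-1}(a^2+h^kB_k).
\]

Cut off $f$ at scale $h$, without changing it near $\Xi(\overline\Omega)$. This preserves the bounds on its derivatives. Put $\Xi^+=\Xi-f\circ\Xi$. On $\Omega$,
\[
Z\Xi^+=(Z\overline\Xi)\,\big(\mu-\dbar f-\mu\,\partial f\big)\circ\Xi .
\]
Therefore
\begin{gather}
a^+\le C_kh^{-m-1}(a^2+h^kB_k),\qquad \|\Xi^+-\Xi\|_3\le Ch^{-m-3}a,\label{eq:a}\\
\|\Xi^+-\Xi\|_{j+1}\le C_jh^{-m-1}a\,(h^{-j}+B_j),\qquad B_j^+\le C_j(B_j+h^{-j}).\label{eq:B}
\end{gather}

\paragraph{Convergence.}
Let $p=2m+6$, $k=6p+2$ and $h_{i+1}=h_i^{3/2}$. Start from $\Xi_0=\id$, with $h_0$ small and $\|\mu_0\|_k\le h_0^p/C$. We claim that
\[
a_i\le h_i^p,\qquad h_i^kB_k^{(i)}\le h_i^{2p}\qquad\text{for all } i .
\]
This holds for $i=0$. If it holds for $i$, then \eqref{eq:a} and \eqref{eq:B} give
\[
a_{i+1}\le Ch_i^{2p-m-1}\le h_{i+1}^p,\qquad B_k^{(i+1)}\le Ch_i^{-k}\le h_{i+1}^{2p-k},
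\]
provided $h_0$ is small. The $C^3$ norms of the corrections add up to $O(h_0^{p-m-3})$. So the iteration can be continued indefinitely, and it converges in $C^3$ to a diffeomorphism $\Xi$ with $Z\Xi=0$ on $\Omega$. Since $h_0$ can be taken arbitrarily small, $\Xi\to\id$ in $C^3$ as $\|\mu_0\|_k\to0$.

It remains to prove smoothness. For every $j\ge1$, \eqref{eq:B} gives $B_j^{(i+1)}=O(h_i^{-j})$. Thus $h_i^jB_j^{(i)}=O(h_i^{j/3})$. Apply \eqref{eq:a} with a large $j$ in place of $k$. If $a_i=O(h_i^s)$ with $s\ge p$, then
\[
a_{i+1}=O(h_i^{2s-m-1})=O(h_{i+1}^{s+1}).
\]
Hence $a_i=O(h_i^s)$ for every $s$. By the first inequality in \eqref{eq:B}, the sequence $\Xi_i$ converges in every $C^j$. \qed

\end{document}
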